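\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\HM}{H^3_{\mathcal M}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
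\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\syn}{\mathrm{Syn}}

\begin{document}
\title{Finiteness of torsion zero-cycles on the square of an elliptic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}

\begin{abstract}
Let $E$ be any elliptic curve over $\bQ$, or more generally over a Galois number field of odd degree. We prove that the torsion subgroup of $\CH_0(E\times E)$ is finite. Earlier results treated the $p$-primary part for $p\geq5$ and for semistable or CM curves.

The proof has a local part and a global part. Locally, we bound the image of motivic cohomology modulo $p^n$ in Galois cohomology, for every $p$ and every type of reduction. Globally, we construct higher Chow cycles on $E\times E$ from Shimura curves without cusps. They realize the expected residues also at the places of additive reduction.

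As an application, $\CH^2$ has finite torsion for all powers of $E$ and for the Kummer surface of $E\times E$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a number field and let $V$ be a smooth projective variety over $F$. Write $\CH^i(V)$ for the Chow group of cycles of codimension $i$. The group $\CH^1(V)$ is finitely generated, and the conjectures of Bass and Bloch predict the same for $\CH^2(V)$. The following weaker question is already open: is $\CH^2(V)_\tor$ finite?

The question is tied to Galois cohomology by the exact sequence
\begin{equation}\label{bloch}
0\to \CH^2(V,1)/p^n\to \HM(V,\bZ/p^n(2))\to \CH^2(V)[p^n]\to0,
\end{equation}
where $\CH^2(V,1)$ is the higher Chow group and the middle term is motivic cohomology. By the work of Bloch and Merkurjev--Suslin \cite{MS}, the cycle map identifies the middle term with the group of classes in $H^3_{\text{\'et}}(V,\bZ/p^n(2))$ that are supported on a divisor.

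Colliot-Th\'el\`ene--Raskind \cite{CTR} and Salberger \cite{Sal} gave a positive answer when $H^2(V,\cO_V)=0$. Without this condition, the analogous statement over $p$-adic fields is false \cite{AS}. The basic test case over number fields is $X=E\times E$ for an elliptic curve $E$. If $E/\bQ$ is semistable of conductor $N$, Langer and Saito \cite{LS} proved that the $p$-primary part of $\CH^2(X)_\tor$ is finite for $p\nmid 6N$. Langer \cite{Lan} treated the primes $p\geq5$ dividing $N$ under further hypotheses. There are related $p$-primary results for CM curves \cite{LR} and for the Fermat quartic \cite{Ots}, and general criteria in \cite{SS}.

The restrictions in \cite{LS} have two sources. The integral $p$-adic Hodge theory used there needs $p\geq5$ and good reduction at $p$. The elements of $\CH^2(X,1)$ used there, due to Mildenhall \cite{Mil} and Flach \cite{Fla}, are made of modular units. So they are confined to $\bQ$, and they account only for the primes of good reduction.

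In this paper, we remove both restrictions.

\begin{mainthm}\label{main}
Let $F/\bQ$ be a Galois extension of odd degree, for instance $F=\bQ$. For every elliptic curve $E$ over $F$, the group $\CH_0(E\times E)_\tor$ is finite.
\end{mainthm}

\subsection{Local results}

Put $T=\Sym^2T_pE$ and $W_n=T/p^n$. A K\"unneth component of the cycle map gives a regulator
\[
\reg:\HM(X,\bZ/p^n(2))\to H^1(K,W_n)
\]
over any base field $K$ of characteristic zero. If $K$ is a local field and $E$ has good reduction, there is also a residue map $\partial_K$ from the source of $\reg$ to the Picard group of the special fibre modulo $p^n$. Both maps are recalled in Section \ref{sec-reg}.

\begin{mainthm}\label{local}
Let $K/\bQ_p$ be a finite extension of ramification degree $e$ and put $i(e)=\lceil (pe+1)/(p-1)\rceil$. Let $E/K$ be an elliptic curve and $x\in\HM(X,\bZ/p^n(2))$.
\begin{enumerate}
\item If $E$ has good reduction and $\partial_Kx=0$, then $32\cdot i(e)!\cdot\reg(x)$ lies in the image of the Bloch--Kato group $H^1_f(K,T)$.
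\item If $E$ has split multiplicative reduction, then $\reg(x)$ maps to zero in $H^1(K,\bZ/p^n)$ under the quotient $W_n\to\bZ/p^n$ given by the Tate uniformization.
\end{enumerate}
\end{mainthm}

The constant in (1) does not depend on $n$, and it is a $p$-adic unit when $p$ is odd and $e=1$. We deduce (1) from results of Pentland \cite{Pen} and Min \cite{Min} on syntomic cohomology of prismatic $F$-gauges.

\subsection{Global results}

Now let $F$ be totally real and let $E/F$ be an elliptic curve. We will assume
\begin{equation}\tag{JL}\label{JL}
[F:\bQ]\text{ is odd, or }j(E)\notin\cO_F.
\end{equation}
For a place $v$ of potentially good reduction, let $\bar E_v$ be the geometric reduction. Let $R_v$ be the space of $G_{F_v}$-invariant elements of trace zero in $\End(\bar E_v)\otimes\bQ$. The residues at these places give a map
\[
r=(r_v):\CH^2(X,1)\otimes\bQ\to\bigoplus_vR_v.
\]

\begin{dfn}
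A finite place $v$ is \emph{scalar} for $E$ if $G_{F_v}$ acts by scalars on $V_\ell E$ for one, equivalently every, prime $\ell$ not below $v$.
\end{dfn}

At a scalar place, a Frobenius element acts by a rational number whose square is the cardinality $q_v$ of the residue field. Hence scalar places have even residue degree over $\bQ$.

\begin{mainthm}\label{cycles}
Assume that $F$ is totally real and \eqref{JL} holds. Then the image of $r$ contains the summand $R_v$ for every place $v$ of potentially good reduction which is not scalar.
\end{mainthm}

For $F=\bQ$ and good $v$, the required cycles are those of \cite{Mil,Fla}. We follow their idea of putting a function on a Hecke correspondence and using the congruence relation; see \cite{Wes,Wan} for other variants of it. In place of a modular unit we take the ratio of the two pullbacks of an arbitrary differential. Its divisor becomes trivial in $E\times E$ modulo horizontal and vertical curves, because the parametrization of $E$ is a Hecke eigenvector. Additive places are reached by base change and corestriction, so Shimura curves over larger fields are used even when $F=\bQ$.

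Theorems \ref{local} and \ref{cycles} lead to the following result. It contains Theorem \ref{main}, since a Galois field of odd degree is totally real and has only odd residue degrees.

\begin{mainthm}\label{general}
Assume that $F$ is totally real, that \eqref{JL} holds, and that $E$ has no scalar place. Then $\CH^2(E\times E)_\tor$ is finite.
\end{mainthm}

\begin{cor}[Corollary \ref{dominated}]
Under these assumptions, $\CH^2(V)_\tor$ is finite for every smooth projective $V/F$ which admits a dominant, generically finite rational map from a power of $E$.
\end{cor}

\begin{rmk}
We do not assume that $E$ is modular. On the other hand, our cycles give nothing at a scalar place, where $\dim R_v=3$. We also prove nothing about products of non-isogenous curves.
\end{rmk}

\section{Mod $p^n$ regulators}\label{sec-reg}

This section fixes the maps used throughout. We write $\HM(X,n)$ for $\HM(X,\bZ/p^n(2))$, and we allow $n=\infty$ for the direct limit.

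\subsection{The regulator}

Let $E$ be an elliptic curve over a field $K$ of characteristic zero and $X=E\times E$. We regard $W_n$ as a quotient of $E[p^n]^{\otimes2}$. The Weil pairing identifies $W_n(-1)$ with $\End(E[p^n])$ modulo scalars. So the trace form identifies the Cartier dual of $W_n$ with the module $\ad_n$ of endomorphisms of trace zero.

The origin of $E$ gives self-adjoint integral K\"unneth projectors. They make $H^1(K,E[p^n]^{\otimes 2})$ a direct summand of $H^3_{\text{\'et}}(X,\bZ/p^n(2))$. The regulator is the composite
\[
\reg:\HM(X,n)\hookrightarrow H^3_{\text{\'et}}(X,\bZ/p^n(2))\to H^1(K,E[p^n]^{\otimes2})\to H^1(K,W_n).
\]
Let $\iota_1,\iota_2$ be multiplication by $-1$ on the two factors of $X$, and let $\tau$ exchange the factors. Put
\[
\varpi=(1-\tau^*)(1-\iota_1^*)(1-\iota_2^*).
\]
Then $\varpi^2=8\varpi$. Let $A(X)\subseteq\CH^2(X)$ be the Albanese kernel.

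\begin{lem}\label{projector}
\begin{enumerate}
\item We have $\reg\circ\varpi=8\,\reg$, and $\varpi$ kills the kernel of $\reg$.
\item The operator $\varpi$ acts on $A(X)$ as multiplication by $8$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) On \'etale cohomology, $(1-\iota_1^*)(1-\iota_2^*)$ is $4$ on the summand $H^1(K,E[p^n]^{\otimes2})$ and zero on the other K\"unneth summands. On this summand $\tau^*=-s$, where $s$ exchanges the tensor factors. So $\varpi=4(1+s)$ there. The map $1+s$ factors through $W_n$, and it induces multiplication by $2$ on $W_n$. Since the cycle map is injective, both claims follow.

(2) For $L/K$ finite and $P,Q\in E(L)$, let $\{P,Q\}=([P]-[0])\times([Q]-[0])$. This symbol is bilinear. Modulo norms of symbols, every zero-cycle is supported on the two axes. Hence the norms of symbols generate $A(X)$, and $\iota_1^*=\iota_2^*=-1$ on $A(X)$.

Apply the relation $[P]+[-P]\sim2[0]$ on the diagonal and on both axes. This gives $2\{P,P\}=\{P,P\}+\{-P,-P\}=0$. By bilinearity $2(1+\tau^*)=0$ on $A(X)$. Thus $\varpi=4(1-\tau^*)=8$.
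\end{proof}

\subsection{Residues}

Let $K$ be a finite extension of some $\bQ_\ell$, with residue field $k$. Suppose $E$ has a smooth proper model $\cE$. Put $\cX=\cE\times\cE$ and $Y=\cX_k$. There is an exact localization sequence \cite{Gei}
\begin{equation}\label{loc}
\HM(\cX,n)\to\HM(X,n)\xrightarrow{\partial_K}\Pic(Y)/p^n.
\end{equation}
An element of $\CH^2(X,1)$ is represented by a sum $\sum(C_i,u_i)$ of curves with rational functions such that $\sum\mathrm{div}(u_i)=0$. Its residue in $\Pic(Y)$ is the sum of the divisors of the $u_i$ on the closures of the $C_i$. Under a finite extension of $K$, residues are multiplied by the ramification degree.

We have
\[
\Pic(Y)=\mathrm{pr}_1^*\Pic(\cE_k)\oplus\mathrm{pr}_2^*\Pic(\cE_k)\oplus\End(\cE_k),
\]
where the last summand consists of the line bundles trivial on both axes. The projection $\kappa$ to $\End(\cE_k)$ sends a divisor to its action as a correspondence. Let $\dagger$ denote the dual isogeny, and let $\Lambda_K\subseteq\End(\cE_k)$ be the subgroup of elements of trace zero. Define
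\[
\theta:\Pic(Y)\to\Lambda_K,\qquad \theta(x)=\kappa(x)-\kappa(x)^\dagger.
\]
The operator $\varpi$ kills the first two summands. On the third, $\iota_i^*=-1$ and $\tau^*=\dagger$. Therefore
\begin{equation}\label{varpi-theta}
\partial_K\circ\varpi=4\,\theta\circ\partial_K.
\end{equation}

Suppose $\ell\neq p$. If $\partial_Kx=0$, then $\reg(x)$ is unramified by \eqref{loc}. For $z\in\CH^2(X,1)$, the image of $\reg(z)$ in $H^1(I_K,W_n)=W_n(-1)$ is $\pm\kappa(\partial_Kz)$, because the cycle map commutes with residues (cf.\ \cite{Fla}). So for an unramified class $c\in H^1(K,\ad_n)$, the local Tate pairing is
\begin{equation}\label{pairing}
\langle c,\reg(z)\rangle=\pm\tr\big(c(\Frob)\,\kappa(\partial_Kz)\big).
\end{equation}

Finally, let $E$ have potentially good reduction over a local field $K_0$, with geometric reduction $\bar E$. The group $G_{K_0}$ acts on $\End(\bar E)$, compatibly with conjugation on the endomorphisms of the prime-to-$\ell$ Tate modules \cite{ST}. For $z\in\CH^2(X,1)$, put
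\[
r_{K_0}(z)=e(K/\bQ_\ell)^{-1}\,\theta(\partial_Kz)\in\End(\bar E)\otimes\bQ,
\]
where $K/K_0$ is any finite extension over which $E$ has good reduction. This does not depend on $K$, and it is $G_{K_0}$-invariant. It is unchanged by restriction, and it turns corestriction into the sum over Galois conjugates. The map $r_v$ of the introduction is $r_{F_v}$.

\section{Local conditions}

We first prove Theorem \ref{local}. Then we convert it into a bound on the size of local conditions.

\subsection{Good reduction}

We use prismatic $F$-gauges as in \cite{Bha}, with the convention that $\bZ_p(1)$ has Hodge--Tate weight $-1$. Vector bundles on $\cO_K^\syn$ are reflexive.

\begin{thm}[{\cite[Proposition 4.12]{Pen}, \cite[Theorem 1 and Proposition 2.2]{Min}}]\label{PM}
Let $K/\bQ_p$ be finite of ramification degree $e$. Let $M$ be a reflexive $F$-gauge on $\cO_K^\syn$ whose \'etale realization $T$ has smallest Hodge--Tate weight $-2$. Then \'etale realization maps $H^1(\cO_K^\syn,M)$ into $H^1_f(K,T)$, and $H^2(\cO_K^\syn,M)$ is killed by $i(e)!$.
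\end{thm}

\begin{proof}[Proof of Theorem \ref{local}(1)]
By \eqref{loc}, the class $x$ extends to $\cX$. The \'etale motivic complex $\bZ/p^n(2)$ on $\cX$ is the $p$-adic \'etale Tate twist \cite[Theorem 1.2]{Gei}, and this is the syntomic complex \cite[Theorem 1.8 and \S5]{BM}. So the \'etale class of $x$ is the image of some $\tilde x\in H^3_{\mathrm{syn}}(\cX,\bZ/p^n(2))$.

Let $\cC$ be the cohomology of $\cE$ as a perfect complex on $\cO_K^\syn$. Its cohomology sheaves are $\cO$, $\cH$ and $\cO\{-1\}$, where $\cH$ is a vector bundle of rank $2$. By the K\"unneth formula,
\[
R\Gamma_{\mathrm{syn}}(\cX,\bZ/p^n(2))=R\Gamma(\cO_K^\syn,(\cC\otimes\cC)\{2\}/p^n),
\]
and the map to the \'etale cohomology of $X$ is induced by \'etale realization (see \cite{Bha,GL,GM}).

The endomorphism $t=1-[-1]^*$ of $\cC$ vanishes on the cohomology sheaves in degrees $0$ and $2$. So $t$ factors through $\tau_{\leq1}\cC$, and its restriction to $\tau_{\leq1}\cC$ factors through $\cH[-1]$. Thus $t^2=\beta\alpha$ for some $\alpha:\cC\to\cH[-1]$ and $\beta:\cH[-1]\to\cC$. Since $t^2=2t$, we get
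\[
4\varpi=(1-\tau^*)(t^2\otimes t^2)=(\beta\otimes\beta)(1+s)(\alpha\otimes\alpha).
\]
Hence $4\varpi$ factors through $M[-2]$, where $M=(\Sym^2\cH)\{2\}$. This is a vector bundle with \'etale realization $T$.

It follows that $32\,\reg(x)=\reg(4\varpi x)$ is obtained from a class $y\in H^1(\cO_K^\syn,M/p^n)$ by applying \'etale realization and then a $G_K$-endomorphism of $T$. By Theorem \ref{PM}, the class $i(e)!\,y$ lifts to $H^1(\cO_K^\syn,M)$, which maps into $H^1_f(K,T)$. Endomorphisms of $T$ preserve $H^1_f(K,T)$, so the claim follows.
\end{proof}

\subsection{Multiplicative reduction}

\begin{proof}[Proof of Theorem \ref{local}(2)]
The Tate uniformization is a topological covering of the Berkovich space $|E^{\mathrm{an}}|$. It defines a class in $H^1(|E^{\mathrm{an}}|,\bZ)$, and hence a class $\lambda\in H^1_{\text{\'et}}(E,\bZ/p^n)$. This class is trivial at the origin, and geometrically it is the quotient $E[p^n]\to\bZ/p^n$ up to sign. Put $\xi=\mathrm{pr}_1^*\lambda\cup\mathrm{pr}_2^*\lambda$.

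The \'etale class of $x$ is supported on a divisor $D\subset X$. The restriction $\xi|_D$ comes from $H^2(|D^{\mathrm{an}}|,\bZ)$, which vanishes because $|D^{\mathrm{an}}|$ has topological dimension one. The \'etale cohomology of the proper curve $D$ agrees with that of $D^{\mathrm{an}}$ \cite{Ber}, so $\xi|_D=0$. Therefore
\[
x\cup\xi\cup a=0\quad\text{in }H^6_{\text{\'et}}(X,\bZ/p^n(3))=\bZ/p^n
\]
for all $a\in H^1(K,\mu_{p^n})$. The K\"unneth projectors are self-adjoint. So this cup product is, up to sign, the Tate pairing of $a$ with the image of $\reg(x)$ in $H^1(K,\bZ/p^n)$. We conclude by local duality.
\end{proof}

\subsection{The size of the local conditions}\label{sec-size}

Let $E$ be an elliptic curve over a number field $F$. For each place $v$ of potentially good reduction, choose a finite extension $K_v/F_v$ over which $E$ has good reduction, with $K_v=F_v$ for almost all $v$. Let $\Sigma$ be the finite set of finite places which are bad for $E$, or ramified over $\bQ$, or have $K_v\neq F_v$.

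Let $\cU_{v,n}\subseteq\HM(X_{F_v},n)$ be the kernel of $\partial_{K_v}$ if $v$ is potentially good, and the whole group if $v$ is potentially multiplicative. Define $\cL_v\subseteq H^1(F_v,W_n)$ by
\[
\cL_v=\begin{cases}
H^1_{\mathrm{ur}}(F_v,W_n)&\text{if }v\notin\Sigma\text{ and }v\nmid p,\\
\reg(\cU_{v,n})&\text{for the other finite }v.
\end{cases}
\]
In all cases $\reg(\cU_{v,n})\subseteq\cL_v$. Put $d_v=[F_v:\bQ_p]$ if $v\mid p$, and $d_v=0$ otherwise.

\begin{prop}\label{size}
There are constants $\gamma_{v,p}$ independent of $n$, equal to $1$ for all but finitely many pairs $(v,p)$, such that
\[
\#\cL_v\leq\gamma_{v,p}\cdot p^{2nd_v}\cdot\#H^0(F_v,W_n).
\]
\end{prop}

\begin{proof}
The group $H^1(F_v,W_n)$ is an extension of $H^2(F_v,T)[p^n]$ by $H^1(F_v,T)/p^n$. So its subgroups have a bounded number of generators as $n$ varies. We may therefore replace $\cL_v$ by $N\cL_v$ for a fixed integer $N\geq1$. This costs a constant, which is $1$ if $p\nmid N$.

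Suppose $v$ is potentially good and $v\nmid p$. By corestriction, $[K_v:F_v]\cL_v$ is unramified. The unramified subgroup has order $\#H^0(F_v,W_n)$.

Suppose $v$ is potentially good and $v\mid p$. By Theorem \ref{local}(1) and corestriction, $N\cL_v$ lies in the image of $H^1_f(F_v,T)$ for $N=32\,[K_v:F_v]\,i(e(K_v/\bQ_p))!$. This integer is prime to $p$ if $v\notin\Sigma$ and $p$ is odd. The rank of $H^1_f(F_v,T)$ is $2d_v+\mathrm{rank}\,H^0(F_v,T)$ by \cite[Corollary 3.8.4]{BK}. Its $p^n$-torsion is the cokernel of $H^0(F_v,T)\to H^0(F_v,W_n)$. Hence $H^1_f(F_v,T)/p^n$ has order $p^{2nd_v}\#H^0(F_v,W_n)$.

Suppose $v$ is potentially multiplicative and $v\nmid p$. Quadratic twists change neither $T$ nor $\ad_n$, so these modules are those of a Tate curve. Local duality gives
\[
\#H^1(F_v,W_n)=\#H^0(F_v,W_n)\cdot\#H^0(F_v,\ad_n).
\]
The endomorphisms of $V_pE$ of trace zero that commute with inertia form the line spanned by the monodromy operator. Frobenius acts on this line by $q_v\neq1$. So the last factor is bounded in $n$. The same argument modulo $p$ shows that it is $1$ if $p\nmid 2\,\ord_v(j(E))(q_v-1)$.

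Suppose $v$ is potentially multiplicative and $v\mid p$. There are finitely many such pairs. The quotient $W_n\to\bZ/p^n$ is defined over $F_v$. Let $W_n'$ be its kernel, an extension of $\mu_{p^n}$ by $\mu_{p^n}^{\otimes2}$. Apply Theorem \ref{local}(2) over an extension of degree at most $2$. It shows that $2\cL_v$ lies in the image of $H^1(F_v,W_n')$, a group of order $O(p^{n(2d_v+1)})$. The kernel of $H^1(F_v,W_n')\to H^1(F_v,W_n)$ is the cokernel of $H^0(F_v,W_n)\to\bZ/p^n$. Its order is at least $p^n/\#H^0(F_v,W_n)$, which gives the bound.
\end{proof}

\section{Cycles from Shimura curves}

In this section we prove Theorem \ref{cycles}. The field $F$ is totally real and \eqref{JL} holds. For a place $w$ of good reduction, $\varphi_w$ denotes the Frobenius endomorphism of the reduction. The main step is the following.

\begin{prop}\label{flach}
Suppose $F\neq\bQ$ and $E$ is modular. For every place $w$ of good reduction there is $z_w\in\CH^2(X,1)$ such that
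\begin{enumerate}
\item $r_v(z_w)=0$ for all places $v\neq w$ of potentially good reduction;
\item $\theta(\partial_{F_w}z_w)=m_w(\varphi_w-\varphi_w^\dagger)$ with $m_w\in\bQ^\times$.
\end{enumerate}
Moreover, there is a nonzero integer $m$ such that $m_w=m$ for almost all $w$ of degree one over $\bQ$.
\end{prop}

\subsection{The construction}

Let $B/F$ be a quaternion algebra split at exactly one real place. We take it split at all finite places if $[F:\bQ]$ is odd. Otherwise we take it ramified at exactly one finite place, where $E$ is potentially multiplicative. For a level $U=\prod U_v$ inside the units of a maximal order, let $S_U$ be the Shimura curve over $F$. It is smooth, projective and connected, but not always geometrically connected. We call $U$ \emph{small} if $S_U$ has no elliptic points.

Suppose $B$ is split at $w$ and $U_w$ is maximal. Write $S=S_U$, and let $Z$ be the curve with additional $\Gamma_0(w)$-level structure. The two degeneracy maps $\pi_1,\pi_2:Z\to S$ have degree $q_w+1$. They are \'etale if $U$ is small. We need two facts about integral models.

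\begin{enumerate}
\item[(I)] Let $v\neq w$ be split in $B$, and let $U$ be small with $U_v$ maximal. Then $S$ and $Z$ have smooth projective models over $\cO_{F_v}$, and $\pi_1,\pi_2$ extend to finite \'etale maps.
\item[(II)] Let $U$ be sufficiently small away from $w$. Then $S$ has a smooth projective model $\cS$ over $\cO_{F_w}$, and $Z$ has a regular model $\cZ$ to which $\pi_1,\pi_2$ extend as finite maps. The special fibre of $\cZ$ is reduced and is the union of two copies of that of $\cS$. On the first copy, $\pi_1$ is an isomorphism and $\pi_2\pi_1^{-1}$ is the $q_w$-Frobenius composed with the action of a central element. On the second copy the roles of $\pi_1,\pi_2$ are exchanged.
\end{enumerate}

See \cite{Car} for (I), and \cite[\S10]{Car}, \cite[\S10]{Jar} for (II). Carayol proves (I) for sufficiently deep level away from $v$. It descends to every small level by taking quotients. Indeed, on a smooth proper relative curve with components of genus at least $2$, an automorphism without fixed points on the generic fibre has none on the special fibre.

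By the Jacquet--Langlands correspondence and Faltings' theorem, $E$ is parametrized by the curves $S_U$. The morphisms to $E$ normalized by the Hodge class, tensored with $\bQ$, realize the automorphic representation of $B^\times$ attached to $E$ \cite[\S3.2]{YZZ}. Its central character is trivial, and it is unramified at the good places.

Choose a small $U$, maximal at all good places but one, and a nonconstant $f:S\to E$ in this representation. The torsion morphisms $S\to E$ form a finite group, namely the torsion of $E$ over the field of constants of $S$. We multiply $f$ by the order of this group. Then $f$ is invariant under the centre, and for every good $w$ with $U_w$ maximal we have
\begin{equation}\label{eigen}
\Tr_{\pi_1}(f\pi_2)=a_wf=\Tr_{\pi_2}(f\pi_1),\qquad a_w\in\bZ.
\end{equation}
Here $\Tr$ is the sum over the fibres in the group $E$. For the one excluded good place we use a second choice of $U$.

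Fix a nonzero rational differential $\eta$ on $S$, with divisor $D$. Put
\[
u=\pi_1^*\eta/\pi_2^*\eta\in F(Z)^\times,\qquad g=(f\pi_1,f\pi_2):Z\to X.
\]
We call a curve in $X$ \emph{fibral} if one of the two projections is constant on it.

\begin{lem}\label{closing}
The zero-cycle $g_*\mathrm{div}(u)$ is a sum of divisors of functions on fibral curves.
\end{lem}

\begin{proof}
As $\pi_1,\pi_2$ are \'etale, $\mathrm{div}(u)=\pi_1^*D-\pi_2^*D$. Put $b=q_w+1-a_w$, and write $\equiv$ for equality modulo divisors of functions on fibral curves.

Let $x$ be a closed point of $S$. The cycle $g_*\pi_1^*[x]$ comes from a divisor on $\{f(x)\}\times E_{F(x)}$. This divisor has degree $q_w+1$ and sum $a_wf(x)$ by \eqref{eigen}. So it is linearly equivalent to $a_w[f(x)]+b[0]$. The same argument applies to $\pi_2$. If $\Delta:E\to X$ is the diagonal, we get
\[
g_*\pi_1^*D\equiv a_w\Delta_*f_*D+b\,f_*D\times[0],\qquad
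g_*\pi_2^*D\equiv a_w\Delta_*f_*D+b\,[0]\times f_*D.
\]

Let $P\in E(F)$ be the sum of $f_*D$. Summing $f\pi_2$ over the principal divisor $\mathrm{div}(u)$ gives $a_wP=(q_w+1)P$, so $bP=0$. Hence $b\,f_*D$ is linearly equivalent to $b\deg(D)[0]$. The two right hand sides therefore agree modulo $\equiv$.
\end{proof}

We define $z_w\in\CH^2(X,1)$ as $g_*(Z,u)$ minus the fibral terms given by Lemma \ref{closing}.

\subsection{The residues}

Let $K$ be a finite extension of some $F_v$ over which $E$ has a smooth proper model $\cE$. By a \emph{vertical valuation} of a curve over $K$ we mean the valuation attached to a component of the special fibre of a normal projective model. We denote it by the smooth projective curve $C$ birational to that component, and we write $\cO_C$ for its valuation ring. Restrictions and extensions of vertical valuations along finite maps are vertical.

A morphism $h$ from the curve to $E$ reduces to a morphism $h_C:C\to\cE_k$. This is nonconstant for only finitely many $C$. For two morphisms put
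\[
\langle h,h'\rangle_C=(h'_C)_*h_C^*\in\End(\cE_k),
\]
which is zero if $h_C$ or $h'_C$ is constant. This pairing is biadditive, and
\[
\langle h',h\rangle_C=\langle h,h'\rangle_C^\dagger,\qquad\langle h,h\rangle_C=\deg h_C.
\]
Let $\pi:Z_K\to S_K$ be finite. The integral closure of $\cO_C$ in $Z_K$ is finite flat over $\cO_C$, and the trace on points of $\cE$ commutes with base change. So for $h:S_K\to E$ and $h':Z_K\to E$ we have
\begin{equation}\label{projection}
\sum_{\Gamma\mid C}e(\Gamma/C)\langle h\pi,h'\rangle_\Gamma=\langle h,\Tr_\pi h'\rangle_C.
\end{equation}

The image of $\Omega^1_{\cO_C/\cO_K}$ in the rational differentials is free of rank one over $\cO_C$. Let $\omega_C$ be a generator. For a vertical valuation $\Gamma$ of $Z_K$, let $C_i$ be its restriction along $\pi_i$, and put
\[
\delta_i(\Gamma)=\ord_\Gamma(\pi_i^*\omega_{C_i}/\omega_\Gamma),\qquad
\psi_\Gamma=\langle f\pi_1,f\pi_2\rangle_\Gamma.
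\]

\begin{lem}\label{different}
We have
\[
\theta(\partial_Kz_w)=\sum_\Gamma\ord_\Gamma(u)(\psi_\Gamma-\psi_\Gamma^\dagger)=\sum_\Gamma\big(\delta_1(\Gamma)-\delta_2(\Gamma)\big)(\psi_\Gamma-\psi_\Gamma^\dagger).
\]
\end{lem}

\begin{proof}
The reductions of fibral curves are fibral, so they are killed by $\kappa$. The contribution of $(Z,u)$ can be computed on a normal model of $Z_K$ to which $g$ extends. This gives the first equality.

Put $n(C)=\ord_C(\eta/\omega_C)$. Then
\[
\ord_\Gamma(u)=e(\Gamma/C_1)n(C_1)-e(\Gamma/C_2)n(C_2)+\delta_1(\Gamma)-\delta_2(\Gamma).
\]
By \eqref{projection} and \eqref{eigen},
\[
\sum_\Gamma e(\Gamma/C_1)n(C_1)\psi_\Gamma=a_w\sum_Cn(C)\deg f_C=\sum_\Gamma e(\Gamma/C_2)n(C_2)\psi_\Gamma^\dagger.
\]
These sums are integers, so they are fixed by $\dagger$. The second equality follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flach}]
Suppose we shrink $U$ away from $w$ and pull back $f$ and $\eta$. Then $g_*(Z,u)$, the element $\theta(\partial_Kz_w)$ and the integer $\deg f$ are all multiplied by the degree of the covering. Since $\Lambda_K$ is torsion-free, we may shrink $U$ in this way for each computation separately.

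(1) Let $v\neq w$ be potentially good, so that $B$ is split at $v$. Let $U^0$ be obtained from $U$ by making $U_v$ maximal. We may assume that $U^0$ is small. Each $\pi_i$ is the pullback of the corresponding map at level $U^0$, which extends to a finite \'etale map of proper models by (I). Hence, for each vertical valuation $C$ of $S_K$, the integral closure of $\cO_C$ in $Z_K$ along $\pi_i$ is \'etale over $\cO_C$. So $\delta_1=\delta_2=0$, and Lemma \ref{different} gives $r_v(z_w)=0$.

(2) Take $K=F_w$ and use (II). By the N\'eron property $f$ extends to $\cS$, so $g$ extends to $\cZ$. Thus only the components $\Gamma$ of the special fibre of $\cZ$ contribute.

If $\Gamma$ lies in the first copy, then $\psi_\Gamma=\deg(f_{C_1})\varphi_w$, because $f$ is invariant under the centre. Here $\delta_1(\Gamma)=0$, and $\delta_2(\Gamma)>0$ since Frobenius kills differentials. If $\Gamma$ lies in the second copy, then $\psi_\Gamma=\deg(f_{C_2})\varphi_w^\dagger$, while $\delta_1(\Gamma)>0$ and $\delta_2(\Gamma)=0$. So each term in Lemma \ref{different} is a nonpositive multiple of $\varphi_w-\varphi_w^\dagger$. On each copy the degrees add up to $\deg f$. This proves (2) with $m_w<0$.

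Finally suppose $F_w=\bQ_\ell$, and let $\Gamma$ lie in the first copy. Write $\omega_{C_2}=dt$. Then $\pi_2^*t=y^\ell+\ell h$ with $y,h\in\cO_\Gamma$, where $dy$ generates the differentials. Hence
\[
\pi_2^*dt=\ell(y^{\ell-1}dy+dh).
\]
The form $y^{\ell-1}dy$ is not exact in characteristic $\ell$, so $\delta_2(\Gamma)=1$. The second copy is treated in the same way. Therefore $m_w=-2\deg f$.
\end{proof}

\subsection{Base change}

To pass from Proposition \ref{flach} to Theorem \ref{cycles}, we use a form of Taylor's potential modularity theorem \cite{Tay}.

\begin{lem}\label{field}
Let $v$ be a finite place of $F$ and let $K_0/F_v$ be finite. There is a totally real extension $F'/F$ of odd degree greater than $1$ such that $E$ is modular over $F'$ and $F'_w\simeq K_0$ for some place $w\mid v$.
\end{lem}

\begin{proof}
Weak approximation and Krasner's lemma give a totally real $F_1/F$ of odd degree greater than $1$, with a place $w_1\mid v$ whose completion is $K_0$. If $E$ has potential complex multiplication, it is modular over $F_1$ and we are done.

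Otherwise, choose $\ell\geq7$ such that $G_{F_1}$ acts on $E[\ell]$ through all of $\GL_2(\bF_\ell)$. Let $Y_E$ be the curve over $F_1$ classifying elliptic curves $E'$ with a symplectic isomorphism $E'[\ell]\simeq E[\ell]$. It is smooth and geometrically connected, and it has a rational point. Suppose we are given finitely many places $t$ and nonempty open subsets of $Y_E(F_{1,t})$. Moret-Bailly's theorem \cite{MB} gives a finite Galois extension $F_2/F_1$ in which these places split, and a point $E'\in Y_E(F_2)$ lying in these open subsets. We apply it to
\begin{itemize}
\item the real places and $w_1$;
\item places whose Frobenius elements on $E[\ell]$ represent all conjugacy classes of $\GL_2(\bF_\ell)$;
\item for each conjugacy class of $\GL_2(\bF_3)$, a further place $t$ and the open set where $E'[3]$ is unramified with Frobenius in that class.
\end{itemize}
The last sets are nonempty for suitable large $t$ by the Weil bounds, since the geometric monodromy on $E'[3]$ is $\mathrm{SL}_2(\bF_3)$.

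A subgroup of a finite group which meets every conjugacy class is the whole group. So $G_{F_2}$ has full image on both $E'[3]$ and $E[\ell]$. By \cite[Theorem 3]{FLS}, full image modulo $3$ implies that $E'$ is modular. Then $E[\ell]$ is modular over $F_2$ with full image, and $E$ is modular over $F_2$ by \cite[Theorem 2]{FLS}.

Let $F'$ be the fixed field of a Sylow $2$-subgroup of $\Gal(F_2/F_1)$. It has odd degree over $F$, and $w_1$ splits in it. Modularity descends along the solvable extension $F_2/F'$ \cite[Lemma 2.2.2]{BLGGT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}]
We may assume $R_v\neq0$. The Weil group of $F_v$ is generated by the lifts of Frobenius. So some lift $\sigma$ is not scalar on $V_\ell E$. Let $L$ be the smallest extension of $F_v^{\mathrm{ur}}$ over which $E$ has good reduction, and let $K_0\subset L$ be the field fixed by $\sigma$. Then $K_0/F_v$ is finite and $K_0^{\mathrm{ur}}=L$. Hence $E$ has good reduction over $K_0$, with Frobenius $\varphi$ acting as $\sigma$.

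As $\varphi$ is not scalar, the elements of trace zero that commute with it form the line $\bQ(\varphi-\varphi^\dagger)$. This line contains $R_v$, so it equals $R_v$. In particular it is fixed by $G_{F_v}$.

Take $F'$ and $w$ as in Lemma \ref{field}. Condition \eqref{JL} still holds over $F'$. Let $z$ be the corestriction to $F$ of the cycle $z_w$ of Proposition \ref{flach}. Every residue of $z_w$ vanishes except the one at $w$, which is a nonzero element of $R_v$. So $r(z)$ is supported at $v$, and $r_v(z)=[K_0:F_v]\,r_w(z_w)$ spans $R_v$.
\end{proof}

\section{Global bounds}

We now bound the classes whose residues all vanish, and then prove Theorem \ref{general}. The field $F$ is again totally real and \eqref{JL} holds.

\subsection{Classes without residues}

The rational adjoint Selmer group of a non-CM curve vanishes by \cite{NT}. We need an integral bound which is trivial for almost all $p$. We obtain it by Flach's reciprocity argument \cite{Fla}, together with a quantitative form of Carayol's observation \cite{Car2} that a deformation is determined by its trace.

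Let $\rho:G_F\to\GL_2(\bZ_p)$ describe $T_pE$. Since $F$ has a real place, $\End_F(E)=\bZ$. By Faltings' theorems \cite{FW}, the ring $R=\rho(\bZ_p[G_F])$ contains $p^{b}M_2(\bZ_p)$ for some $b=b_p$, and we can take $b_p=0$ for almost all $p$.

\begin{lem}\label{trace}
Let $c:G_F\to\ad_n$ be a cocycle with $\tr(c(\sigma)\rho(\sigma))=0$ for all $\sigma$. Then $2p^{3b}c$ is a coboundary.
\end{lem}

\begin{proof}
The rule $D(\sigma)=c(\sigma)\rho(\sigma)$ defines a derivation $D:\bZ_p[G_F]\to M_2(\bZ/p^n)$ with $\tr\circ D=0$. If $\rho(x)=0$, then $\tr(D(x)\rho(y))=\tr D(xy)=0$ for all $y$, so $p^bD(x)=0$. Hence $D'=p^bD$ is a derivation of $R$.

Let $e_{ij}$ be the matrix units, and put $x_i=p^be_{i1}$ and $y_i=p^be_{1i}$. Then $\sum x_iy_i=p^{2b}$. For $a\in R$ we have $\sum ax_i\otimes y_i=\sum x_i\otimes y_ia$ in $R\otimes_{\bZ_p}R$. Apply $x\otimes y\mapsto D'(x)y$ to this identity. With $t=\sum D'(x_i)y_i$, we get
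\[
p^{2b}D'(a)=ta-at.
\]
Thus $p^{3b}c(\sigma)=t-\rho(\sigma)t\rho(\sigma)^{-1}$. Finally, $2t-\tr(t)$ lies in $\ad_n$.
\end{proof}

Choose fields $K_v$ as in Subsection \ref{sec-size}. Let $\cU_n\subseteq\HM(X,n)$ be the group of classes killed by $\partial_{K_v}$ for all potentially good $v$.

\begin{prop}\label{selmer}
Suppose $F\neq\bQ$ and $E$ is modular. For each $p$ there is a power $C_p$ of $p$, equal to $1$ for almost all $p$, which kills $\reg(\cU_n)$ for all $n\leq\infty$.
\end{prop}

\begin{proof}
Every class has only finitely many nonzero residues. So $\cU_\infty=\varinjlim\cU_n$, and we may take $n$ finite. Put $\cL_v=H^1(F_v,W_n)$ at the real places. Let $\Sel\subseteq H^1(F,W_n)$ be the Selmer group defined by the $\cL_v$. Let $\Sel^\perp\subseteq H^1(F,\ad_n)$ be the one defined by their orthogonal complements. Since $\reg(\cU_n)\subseteq\Sel$, it is enough to bound $\#\Sel$.

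Let $c$ be a cocycle representing a class of $\Sel^\perp$. Let $w\notin\Sigma$ be a place with $w\nmid p$ and $m_w=m$. By Proposition \ref{flach}(1) and \eqref{varpi-theta}, the class $\reg(\varpi z_w)=8\,\reg(z_w)$ lies in $\cL_v$ for all $v\neq w$. By global reciprocity, its pairing with $c$ at $w$ is zero. By Proposition \ref{flach}(2), we have $2\kappa(\partial_{F_w}z_w)\equiv2m\varphi_w$ modulo $\bZ$. So \eqref{pairing} gives
\[
8m\,\tr\big(c(\Frob_w)\rho(\Frob_w)\big)=0.
\]
These places $w$ have density one. By the Chebotarev theorem, the same identity holds for every element of $G_F$. Lemma \ref{trace} then shows that $16mp^{3b}$ kills $\Sel^\perp$.

The classes in $\Sel^\perp$ are unramified outside $\Sigma$, $p$ and $\infty$. So the number of generators of $\Sel^\perp$ is bounded in $n$, as in the proof of Proposition \ref{size}. Hence $\#\Sel^\perp$ is bounded in $n$, and it is $1$ for almost all $p$.

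The Greenberg--Wiles formula \cite[Theorem 8.7.9]{NSW} reads
\[
\#\Sel=\#\Sel^\perp\cdot\frac{\#H^0(F,W_n)}{\#H^0(F,\ad_n)}\cdot\prod_v\frac{\#\cL_v}{\#H^0(F_v,W_n)}.
\]
For any good $w\nmid p$, the group $H^0(F,W_n)$ is killed by $\det(1-\Frob_w\mid T)$. This is a nonzero integer independent of $p$. By Proposition \ref{size}, the finite places contribute at most $p^{2n[F:\bQ]}\prod_v\gamma_{v,p}$. Complex conjugation fixes a direct summand of $T$ of rank $2$. So each real place contributes at most $p^{-2n}$ if $p$ is odd, and at most $8\cdot p^{-2n}$ if $p=2$. The powers of $p^n$ cancel. Thus $\#\Sel$ is bounded in $n$ and equals $1$ for almost all $p$.
\end{proof}

\subsection{Finiteness of the torsion}

Let $V$ be a smooth projective variety over $F$, with a smooth projective model $\cV$ over $\cO_F[1/N]$. We say that $V$ has \emph{enough residues} if, for some such model, the map
\[
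\CH^2(V,1)\to\bigoplus_{v\nmid N}\Pic(\cV_v)
\]
has torsion cokernel. The next lemma is a standard step (cf.\ \cite{CTR,LS}).

\begin{lem}\label{exponent}
If $V$ has enough residues and $\CH^2(V)_\tor$ has finite exponent, then $\CH^2(V)_\tor$ is finite.
\end{lem}

\begin{proof}
Fix $p$ and enlarge $N$ so that $p\mid N$. By the localization sequence, $\CH^2(\cV)\to\CH^2(V)$ is surjective with torsion kernel. So it is surjective on $p$-primary torsion. The group $\CH^2(\cV)[p]$ is finite, being a subquotient of $H^3_{\text{\'et}}(\cV,\bZ/p(2))$ \cite{CTR}. Hence the $p$-primary torsion of $\CH^2(V)$ is cofinitely generated. It has finite exponent, so it is finite, and it vanishes for almost all $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
\emph{Step 1: enough residues.} For good $v$, the space $\Pic(\cX_v)\otimes\bQ$ is spanned by the two axes, the diagonal and $R_v$. Take $a\in F^\times$ whose divisor is a nonzero multiple of $v$. Placing the constant function $a$ on an axis or on the diagonal gives a multiple of that class, supported at $v$. The summand $R_v$ is reached by Theorem \ref{cycles} and \eqref{varpi-theta}. So $X$ has enough residues. As $\CH^2(X)/A(X)$ is finitely generated, it remains to show that $A(X)_\tor$ has finite exponent.

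\emph{Step 2: removing the residues.} Take $K_v=F_v$ at the good places. At the other potentially good places, take $K_v/F_v$ Galois, with group $G_v$, such that $E$ has good reduction over $K_v$. Let $d$ be the product of the degrees $[K_v:F_v]$. Write $\Lambda_v=\Lambda_{K_v}$, and put $G_v=1$ at the good places. Then $\Lambda_v^{G_v}\otimes\bQ=R_v$.

Let $\bar x\in A(X)$ have order a power of $p$. Lift it to $x\in\HM(X,\infty)$ by \eqref{bloch}. The element $\theta(\partial_{K_v}x)\in\Lambda_v\otimes\bQ_p/\bZ_p$ is $G_v$-invariant, and it is zero for almost all $v$. Taking norms, we see that $d\,\theta(\partial_{K_v}x)$ comes from $\Lambda_v^{G_v}\otimes\bQ_p/\bZ_p$.

There is no scalar place, so Theorem \ref{cycles} shows that $\CH^2(X,1)\to\bigoplus_v\Lambda_v^{G_v}$ has torsion cokernel. This map therefore becomes surjective after tensoring with $\bQ_p/\bZ_p$. Choose $y\in\CH^2(X,1)\otimes\bQ_p/\bZ_p$ with $\theta\partial_{K_v}(dx-y)=0$ for all $v$, and put
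\[
x'=\varpi(dx-y).
\]
By \eqref{varpi-theta}, we have $\partial_{K_v}x'=0$ for all potentially good $v$. By Lemma \ref{projector}(2), the image of $x'$ in $\CH^2(X)$ is $8d\bar x$.

\emph{Step 3: the bound.} Fix one extension $F'/F$ as in Lemma \ref{field}. Apply Proposition \ref{selmer} over $F'$, using the composita $K_vF'_{v'}$ for $v'\mid v$. These choices do not depend on $p$. The restriction of $x'$ to $F'$ lies in $\cU_\infty$, so its regulator is killed by $C_p$. By corestriction, $[F':F]\,C_p\,\reg(x')=0$.

Lemma \ref{projector}(1) now shows that $[F':F]\,C_p$ kills $\varpi x'=8x'$. Hence
\[
64\,d\,[F':F]\,C_p\cdot\bar x=0.
\]
Since $C_p=1$ for almost all $p$, the group $A(X)_\tor$ has finite exponent.
\end{proof}

\section{Examples}

We finish with some further varieties covered by Theorem \ref{general}, and with an example over a field of even degree.

\subsection{Varieties dominated by powers of $E$}

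\begin{cor}\label{dominated}
Let $E/F$ be as in Theorem \ref{general}. Let $V/F$ be smooth and projective, with a dominant, generically finite rational map $E^r\dashrightarrow V$ over $F$. Then $\CH^2(V)_\tor$ is finite.
\end{cor}

\begin{proof}
First take $V=E^r$. The integral Chow motive of $E$ is $\mathbf 1\oplus h\oplus\mathbb L$ with $h=h^1(E)$. So $\CH^2(E^r)$ is a finite direct sum of groups $\CH^i(h^{\otimes j})$ with $i\leq2$. Those with $i\leq1$ are finitely generated. For $j\leq2$, the group $\CH^2(h^{\otimes j})$ is a summand of $\CH^2(E^2)$. For $j\geq3$, its torsion is by \eqref{bloch} a subquotient of
\[
H^{3-j}\big(F,H^1(E_{\bar F},\widehat\bZ)^{\otimes j}\otimes\bQ/\bZ(2)\big).
\]
This vanishes for $j\geq4$. For $j=3$ it is finite, by the Weil bounds at two good places of distinct residue characteristics. So $\CH^2(E^r)_\tor$ is finite. Also $E^r$ has enough residues, because the Picard group of each good reduction is generated by pullbacks from at most two factors.

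In general, blow up smooth centres to obtain $\tilde V\to E^r$ and a generically finite morphism $\psi:\tilde V\to V$. Each blow-up adds a finitely generated summand to $\CH^2$. It also preserves the property of having enough residues. Indeed, the new divisor classes are the components of the reductions of the exceptional divisors. Multiples of them are residues of elements of the fields of constants of these divisors.

Since $\psi_*\psi^*=\deg\psi$, the group $\CH^2(V)_\tor$ has finite exponent. The same identity holds on almost all reductions, and residues commute with $\psi_*$. So $V$ has enough residues, and Lemma \ref{exponent} applies.
\end{proof}

For instance, the Kummer surface of $E\times E$ has finitely many torsion zero-cycles for every elliptic curve $E/\bQ$. When $E$ has no complex multiplication, this is a K3 surface of geometric Picard number $19$.

\subsection{A real quadratic example}

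Let $F=\bQ(\sqrt2)$ and
\[
E:\ y^2=(x-3)(x^2-2-\sqrt2).
\]
This curve has multiplicative reduction at the prime $(7-\sqrt2)$ of norm $47$, so \eqref{JL} holds. The field $F(E[2])=\bQ(\sqrt{2+\sqrt2})$ is cyclic of degree $4$ over $\bQ$.

A place $v$ of even residue degree lies over an odd prime which is inert in $F$. Such a prime is also inert in the quartic field. So $G_{F_v}$ acts nontrivially on $E[2]$, and hence not by scalars on $T_2E$. Thus $E$ has no scalar place, and $\CH_0(E\times E)_\tor$ is finite by Theorem \ref{general}.

\end{document}
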